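\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem*{congr}{Congruence property}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ve}{\mathrm{Vec}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\units}{(\ZZ/N\ZZ)^{\times}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Categorical property T]{The Galois orbit of the vacuum:
a proof of categorical property T}
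\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{fusion categories, global dimension, Galois action, FC sets}

\begin{abstract}
We prove that every complex fusion category other than $\Ve$ has global
dimension at least $(5-\sqrt5)/2$. This settles the question of
`categorical property T' raised by Etingof, Nikshych and Ostrik. For
spherical categories we determine all global dimensions up to $2$ and
show that they cannot accumulate below $\sqrt5$, which answers questions
of Ostrik. The results follow from one inequality, derived from the
Galois action on the modular data of a Drinfeld center.
\end{abstract}

\maketitle

\section{Introduction}

The global dimension of a fusion category, i.e.\ the sum of the squared
norms of its simple objects, plays the part of the order of a finite
group. It need not be an integer, and it may be smaller than the number
of simple objects: the Yang--Lee category has two simple objects and
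dimension $(5-\sqrt5)/2\approx1.382$. Let $\cX\subseteq[1,\infty)$ be the
set of global dimensions of complex fusion categories, and $\cX_s$ the
subset coming from spherical ones. Etingof, Nikshych and Ostrik
\cite[p.~596]{ENO} asked whether $\cX$ is discrete, and whether at least
the point $1=\dim\Ve$ is isolated in it. By analogy with Kazhdan's
property, they called the latter statement categorical property T. The
aim of this paper is to prove it, with the best possible constant.

The strongest earlier results that we know of are those of Ostrik
\cite{O19}, and they concern $\cX_s$. He showed that a nontrivial
spherical category has dimension greater than $4/3$, and that
$\cX_s\cap[1,M]$ is finite for $M<\sqrt2$. A computer search by Etingof
and Ostrik \cite[Appendix]{O19} then showed that the Yang--Lee dimension
is the only point of $\cX_s$ between $1$ and $4\sqrt3/5\approx1.386$.
Passing to the sphericalization of an arbitrary category doubles the
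dimension, so these bounds say nothing about $\cX$. Ostrik asked
\cite[\S1.2]{O19} for a bound that does not assume sphericality, whether
$\sqrt2$ is a limit point of $\cX_s$, and whether $\cX_s$ has points
between the Yang--Lee dimension and $\sqrt2$. He also suggested that the
next point of $\cX_s$ is the smallest root $\kappa\approx1.841$ of
$t^3-14t^2+49t-49$.

We answer all these questions of Ostrik, without using a computer. We
show that
\begin{align*}
\cX\cap[1,\tfrac{10}{7}]&=\Bigl\{1,\ \tfrac{5-\sqrt5}{2}\Bigr\},\\
\cX_s\cap[1,2]&=\Bigl\{1,\ \tfrac{5-\sqrt5}{2},\ \kappa,\
\tfrac{15-5\sqrt5}{2},\ 2\Bigr\},
\end{align*}
and that $\cX_s\cap[1,M]$ is finite for every $M<\sqrt5$. Note that
$10/7>\sqrt2$. We also bound the degree of every element of $\cX$ in
terms of its size. The discreteness of the whole of $\cX$ is not settled
here.

We use the language of Bantay's theory of FC sets \cite{B19}, which are
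the sets of simple objects of a modular category that are closed under
fusion. An FC set partitions the simple objects into blocks, and Bantay
shows that Galois permutations map blocks to blocks. He proves that the
dimensions in a local FC set are integers by using the modular group to
restrict where the block of the vacuum can be sent. Our argument also
concerns this block. The Galois images of that block give orthonormal vectors,
and if the global dimension is close to $1$, then these vectors are
nearly fixed by the modular group, so there can only be few of them. An
FC set with two elements compensates for the doubling caused by
sphericalization. Since \cite{B19} treats unitary models, while the
categories of interest here are not unitary, we prove directly what we
need about blocks. The use of conductors has a precursor in the arguments
of Ostrik \cite{O15} and Larson \cite{L14}, who treat categories of small
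rank by counting the roots of unity needed to express a square root.

Section~\ref{sec:prelim} collects the published results that we use.
Section~\ref{sec:orbit} describes the Galois orbit of the block of the
vacuum, and Section~\ref{sec:ineq} derives from it the conductor
inequality, Theorem~\ref{thm:ineq}. Section~\ref{sec:spherical} applies
this to spherical categories, leading to Theorems~\ref{thm:finite} and
\ref{thm:list}, while Section~\ref{sec:T} proves property T in
Theorem~\ref{thm:T}.

\section{Preliminaries}\label{sec:prelim}

Let $\cC$ be a fusion category over $\CC$. We write $D=\dim\cC$ for its
global dimension and $\Delta=\FP\cC$ for its Frobenius--Perron dimension.
The number $D$ is a totally positive algebraic integer, and $D>1$ unless
$\cC\simeq\Ve$ \cite[Theorem~2.3, Remark~2.5]{ENO}. Twisting by an
automorphism $\sigma$ of $\CC$ gives a fusion category $\cC^\sigma$ with
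global dimension $\sigma(D)$ and the same fusion rules, and $\cC^\sigma$
admits a spherical structure iff $\cC$ does. We shall need the following
facts \cite[Propositions~8.21--8.23, Corollary~8.54]{ENO}.
\begin{enumerate}
\item[(A)] $D/\Delta$ is an algebraic integer and $D/\Delta\le1$. If
$D=\Delta$, then $\cC$ admits a spherical structure.
\item[(B)] The Frobenius--Perron dimensions of objects are real
cyclotomic integers. Hence all conjugates of $\Delta$ are real and at
least $1$.
\end{enumerate}

Every fusion category has a sphericalization $\widetilde\cC$
\cite[Remark~3.1, Proposition~5.14]{ENO}. Its simple objects are the
pairs $(X,a)$, where $X$ is simple and $a\colon X\to X^{**}$ is an
isomorphism such that $a^{**}a$ is the canonical isomorphism
$X\to X^{****}$. For each $X$ there are two choices of $a$, which differ
by a sign. The maps $a$ define a spherical structure on $\widetilde\cC$,
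and $\dim\widetilde\cC=2D$, $\FP\widetilde\cC=2\Delta$.

We shall treat two settings at the same time. In the \emph{spherical
setting} $\cC$ is spherical, and we put $\cA=\cC$ and $m=1$. In the
\emph{general setting} $\cC$ is arbitrary, and we put $\cA=\widetilde\cC$
and $m=2$. In both, $\cA$ is a spherical fusion category of dimension
$mD$. Its Drinfeld center $\cZ$ is modular, of dimension $(mD)^2$
\cite{M03}, and $\FP\cZ=(m\Delta)^2$ \cite[Proposition~8.12]{ENO}.

We denote the simple objects of $\cZ$ by $p,q,\dots$, and the unit object
(the vacuum) by $0$. The dimension $d_p$ of $p$ is a nonzero real
algebraic integer, and its twist $\theta_p$ is a root of unity. Let $T$
be the diagonal matrix of twists, and let $S$ be the $S$-matrix,
normalized by
\begin{equation}\label{eq:S0}
S_{0p}=\frac{d_p}{mD}.
\end{equation}
These matrices act on the space with orthonormal basis $e_p$, whose inner
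product we take to be linear in the first argument. The matrix $S$ is
symmetric and unitary \cite[Proposition~2.12]{ENO}, and $S^2$ permutes
the basis by duality. The characters of the fusion ring of $\cZ$ are the
maps $q\mapsto S_{qp}/S_{0p}$.

The Galois action on modular data goes back to \cite{BG,CG}, and its
relation to congruence subgroups to \cite{B03}. We use it in the
following form \cite[Theorem~6.7]{NS}, \cite[Theorem~II]{DLN}. Let $N$ be
the order of $T$, and for $\ell\in\units$ let $\sigma_\ell$ be the
automorphism $\zeta_N\mapsto\zeta_N^\ell$ of $\QQ(\zeta_N)$.

\begin{congr}
The entries of $S$ lie in $\QQ(\zeta_N)$, and there is a representation
$\rho$ of $\mathrm{SL}_2(\ZZ/N\ZZ)$ with
$\rho\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)=S$ and
$\rho\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)=T$. For
$\ell\in\units$, the matrix
$G_\ell=\rho\left(\begin{smallmatrix}\ell&0\\0&\ell^{-1}
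\end{smallmatrix}\right)$ is a signed permutation matrix, and
\begin{equation}\label{eq:galois}
\sigma_\ell(S)=G_\ell S=SG_\ell^{-1}.
\end{equation}
\end{congr}

Note that $\rho$ is unitary, because $S$ and $T$ are. We put
$U=\rho\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, so
that $STS^{-1}=U^{-1}$.

\section{The Galois orbit of the vacuum}\label{sec:orbit}

In the general setting, $\cA$ contains the invertible object
$\delta=(\mathbf 1,-\mathrm{id})$, of dimension $-1$. Tensoring with
$\delta$ on either side sends $(X,a)$ to $(X,-a)$, so the unit
constraints of $\cC$ define a half-braiding on $\delta$. In this way
$\delta$ becomes an invertible object of $\cZ$ of order $2$, with trivial
self-braiding. In particular $\theta_\delta^2=1$.

\begin{defn}
Put $\g=\{0\}$ in the spherical setting and $\g=\{0,\delta\}$ in the
general one. The \emph{block} of a simple object $p$ is the set
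$\g p=\{\alpha\otimes p\mid\alpha\in\g\}$, and the \emph{block vector} is
\[
b=\sum_{\alpha\in\g}d_\alpha e_\alpha .
\]
\end{defn}

Thus $\g$ is an FC set with $m$ elements that braid trivially with each
other, and it is the block of the vacuum. For $\alpha\in\g$, the double
braiding of $\alpha$ with a simple object $p$ is a sign, whence
\begin{equation}\label{eq:sign}
S_{\alpha p}=\pm S_{0p}.
\end{equation}

\begin{lem}\label{lem:b}
$T^mb=b$, $\ip bb=m$ and $\ip{Sb}{b}=m/D$.
\end{lem}

\begin{proof}
The first two claims hold because $\theta_\alpha^m=1$ and
$d_\alpha=\pm1$ for $\alpha\in\g$. For $\alpha,\beta\in\g$ the double
braiding is trivial, so $S_{\alpha\beta}=d_\alpha d_\beta/(mD)$. Hence
$\ip{Sb}{b}=m^2/(mD)$.
\end{proof}

So the block vector sees the dimension of $\cC$ itself, and not that of
$\cA$. Since $b$ has rational entries, Eq.~\eqref{eq:galois} gives
\begin{equation}\label{eq:conj}
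\frac{m}{\sigma_\ell(D)}=\ip{G_\ell Sb}{b}=\ip{Sb}{G_\ell^{-1}b}.
\end{equation}
The next result is our version of the fact that Galois permutations map
blocks to blocks \cite[\S6]{B19}.

\begin{lem}\label{lem:blocks}
For every $\ell\in\units$, the vector $G_\ell b$ is either equal to $b$
or orthogonal to it. In the first case $G_\ell e_0=\pm e_\alpha$ for some
$\alpha\in\g$.
\end{lem}

\begin{proof}
For $\alpha\in\g$, let $N_\alpha$ be the permutation matrix
$e_p\mapsto e_{\alpha\otimes p}$. Since the columns of $S$ give
characters of the fusion ring, $N_\alpha S=S\Lambda$, where $\Lambda$ is
diagonal with entries $S_{\alpha p}/S_{0p}$. These entries are rational
by Eq.~\eqref{eq:sign}. Applying $\sigma_\ell$, we get
\[
N_\alpha G_\ell S=G_\ell S\Lambda=G_\ell N_\alpha S ,
\]
so $G_\ell$ commutes with $N_\alpha$. If $G_\ell e_0=\pm e_p$, it follows
that
\[
G_\ell b=\pm\sum_{\alpha\in\g}d_\alpha e_{\alpha\otimes p}.
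\]
If $p\notin\g$, the block $\g p$ is disjoint from $\g$, and $G_\ell b$ is
orthogonal to $b$. If $p\in\g$, then $G_\ell b=\pm b$. The minus sign is
impossible, since by Eq.~\eqref{eq:conj} it would make $\sigma_\ell(D)$
negative.
\end{proof}

\begin{defn}
Let $H=\{\ell\in\units\mid G_\ell b=b\}$. The \emph{field of the block}
is the fixed field $F\subseteq\QQ(\zeta_N)$ of $H$. We write
$\Gamma=\units/H$ for its Galois group, and $k=|\Gamma|$ for its degree.
\end{defn}

\begin{lem}\label{lem:field}
The field $F$ is real, and it contains $D$ and $\Delta$. Moreover,
$\sigma(D)/D$ is an algebraic unit for every $\sigma\in\Gamma$.
\end{lem}

\begin{proof}
The matrix $G_{-1}=S^2$ fixes $b$, because the elements of $\g$ are
self-dual. Hence $-1\in H$, and $F$ is real. That $D\in F$ follows from
Eq.~\eqref{eq:conj}.

The Frobenius--Perron character of $\cZ$ is $q\mapsto S_{qp}/S_{0p}$ for
some $p$. By the unitarity of $S$,
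\[
(m\Delta)^2=\FP\cZ=\sum_q\frac{|S_{qp}|^2}{S_{0p}^2}=\frac1{S_{0p}^2},
\]
so $\Delta=\pm1/(mS_{0p})$. For $\ell\in H$, Lemma~\ref{lem:blocks} and
Eqs.~\eqref{eq:galois} and \eqref{eq:sign} give
$\sigma_\ell(S_{p0})=\pm S_{p\alpha}=\pm S_{p0}$ with some $\alpha\in\g$.
Thus $\sigma_\ell(\Delta)=\pm\Delta$, and the sign is $+$ by (B).

Finally, for arbitrary $\ell$ we have $\sigma_\ell(S_{00})=\pm S_{0q}$
for some $q$. By Eq.~\eqref{eq:S0}, $D/\sigma_\ell(D)=\pm d_q$ is an
algebraic integer. Its norm is $1$, so it is a unit.
\end{proof}

\begin{rem}
The last assertion of Lemma~\ref{lem:field} is Ostrik's theorem that the
global dimension is a $d$-number \cite{O09}. For related results on
fields generated by dimensions, see \cite{GS}.
\end{rem}

\section{The conductor inequality}\label{sec:ineq}

The characters of $\Gamma$ are Dirichlet characters modulo $N$, and they
are even because $F$ is real. We denote the conductor of a Dirichlet
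character $\chi$ by $f(\chi)$, and put
\[
f_m(\chi)=\frac{f(\chi)}{\gcd\bigl(f(\chi),m^2\bigr)}.
\]
Thus $f_1(\chi)=f(\chi)$, while $f_2(\chi)$ equals $f(\chi)/4$ if
$f(\chi)$ is even and $f(\chi)$ if it is odd.

The following estimate holds in any unitary representation of
$\mathrm{SL}_2(\ZZ/N\ZZ)$. It is a form of the classical computation of
the modulus of a Gauss sum.

\begin{lem}\label{lem:angle}
Let $v$ be a unit vector such that $T^mv=v$ and $G_\ell v=\chi(\ell)v$
for all $\ell\in\units$. If $w$ is a unit vector with $U^mw=w$, then
\[
|\ip wv|\le f_m(\chi)^{-1/2}.
\]
\end{lem}

\begin{proof}
The orthogonal projection onto the vectors fixed by $U^m$ is
$P=\frac1N\sum_{c\bmod N}U^{mc}$. Put $\phi(c)=\ip{U^{mc}v}{v}$. Then
$|\phi(c)|\le1$, and
\begin{equation}\label{eq:proj}
|\ip wv|^2\le\|Pv\|^2=\frac1N\sum_{c\bmod N}\phi(c).
\end{equation}
If $\ell=1+xy$ is invertible modulo $N$, then
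\[
\begin{pmatrix}1&x\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\y&1\end{pmatrix}=
\begin{pmatrix}1&0\\y/\ell&1\end{pmatrix}
\begin{pmatrix}\ell&0\\0&\ell^{-1}\end{pmatrix}
\begin{pmatrix}1&x/\ell\\0&1\end{pmatrix}.
\]
Take $x=ma$ and $y=mc$. Since $v$ is fixed by the unitary operator $T^m$,
we obtain
\begin{equation}\label{eq:phi}
\phi(c)=\ip{T^{ma}U^{mc}v}{v}=\chi(\ell)\,\phi(c/\ell)
\end{equation}
whenever $\ell=1+m^2ac$ is invertible.

For a divisor $g$ of $N$, let $\Phi_g$ be the sum of $\phi(c)$ over the
residues $c$ with $\gcd(c,N)=g$. For each such $c$, every $\ell\in\units$
that is congruent to $1$ modulo $\gcd(m^2g,N)$ has the form $1+m^2ac$.
Division by $\ell$ permutes these residues, so Eq.~\eqref{eq:phi} gives
$\Phi_g=\chi(\ell)\Phi_g$ for all such $\ell$. Therefore $\Phi_g=0$
unless $f(\chi)$ divides $m^2g$, that is, unless $f_m(\chi)$ divides $g$.

Hence the sum in Eq.~\eqref{eq:proj} may be restricted to the residues
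$c$ divisible by $f_m(\chi)$. There are $N/f_m(\chi)$ of these, which
proves the claim.
\end{proof}

For $\sigma\in\Gamma$ and a character $\chi$ of $\Gamma$ we put
\[
x_\sigma=\frac1{\sigma(D)},\qquad
s_\chi=\sum_{\sigma\in\Gamma}\chi(\sigma)\,x_\sigma .
\]

\begin{thm}[Conductor inequality]\label{thm:ineq}
For every character $\chi$ of $\Gamma$,
\begin{equation}\label{eq:main}
|s_\chi|\le f_m(\chi)^{-1/2}.
\end{equation}
In particular, $\sum_\sigma x_\sigma\le1$.
\end{thm}

\begin{proof}
Let $u=b/\sqrt m$. The vector $G_\ell u$ depends only on the image
$\sigma$ of $\ell$ in $\Gamma$, and we denote it by $u^\sigma$. By
Lemma~\ref{lem:blocks}, the $k$ vectors $u^\sigma$ are orthonormal. They
are fixed by $T^m$, because $u$ is and
$T^mG_\ell=G_\ell T^{m\ell^{-2}}$. Consequently,
\[
u_\chi=\frac1{\sqrt k}\sum_{\sigma\in\Gamma}
\overline{\chi(\sigma)}\,u^\sigma
\]
is a unit vector with $T^mu_\chi=u_\chi$ and
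$G_\ell u_\chi=\chi(\ell)u_\chi$. Moreover,
$u=k^{-1/2}\sum_\chi u_\chi$.

By Eq.~\eqref{eq:galois}, $G_\ell Su_\chi=\overline{\chi(\ell)}Su_\chi$.
Hence $Su_\chi$ is orthogonal to $u_\psi$ unless $\psi=\overline\chi$,
and Eq.~\eqref{eq:conj} becomes
\[
x_\sigma=\frac1k\sum_\chi\overline{\chi(\sigma)}\,
\ip{Su_\chi}{u_{\overline\chi}}.
\]
By Fourier inversion, $s_\chi=\ip{Su_\chi}{u_{\overline\chi}}$. The unit
vector $Su_\chi$ is fixed by $ST^mS^{-1}=U^{-m}$, so
Lemma~\ref{lem:angle} applies with $v=u_{\overline\chi}$ and $w=Su_\chi$.
\end{proof}

\begin{rem}\label{rem:sharp}
For $m=1$ the inequality is sharp. Let $p\ge5$ be prime. The integer spin
part of $\mathrm{SU}(2)$ at level $p-2$ has spherical Galois conjugates
of dimensions
\[
\frac{p}{4\sin^2(\pi j/p)},\qquad 1\le j\le\frac{p-1}2 .
\]
The reciprocals $\frac2p\bigl(1-\cos\frac{2\pi j}{p}\bigr)$ add up to
$1$. For nontrivial $\chi$, the number $-ps_\chi$ is a Gauss sum, so
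$|s_\chi|=p^{-1/2}$. Equality also holds for the Haagerup dimensions
$(39\pm9\sqrt{13})/2$, whose reciprocals differ by $1/\sqrt{13}$.
\end{rem}

\begin{cor}\label{cor:bounds}
One has
\begin{equation}\label{eq:l1}
\frac1D\le\frac1k\sum_\chi f_m(\chi)^{-1/2},
\end{equation}
and for all $\sigma,\tau\in\Gamma$
\begin{equation}\label{eq:l2}
(x_\sigma-x_\tau)^2\le\frac2k\sum_{\chi\ne1}\frac1{f_m(\chi)}.
\end{equation}
The bound \eqref{eq:l1} also holds with any conjugate of $D$ in place
of $D$.
\end{cor}

\begin{proof}
The first and last claims follow from
$x_\sigma=\frac1k\sum_\chi\overline{\chi(\sigma)}s_\chi$. If $\bar x$ is
the mean of the numbers $x_\sigma$, then by Parseval's identity
\[
(x_\sigma-x_\tau)^2\le2\sum_{\gamma\in\Gamma}(x_\gamma-\bar x)^2
=\frac2k\sum_{\chi\ne1}|s_\chi|^2. \qedhere
\]
\end{proof}

Since only few characters have small conductor, a category of small
dimension has a small Galois orbit.

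\begin{cor}\label{cor:degree}
The global dimension $D$ of any fusion category is an algebraic integer
of degree at most $12D^4$.
\end{cor}

\begin{proof}
We use the general setting. A primitive character with $f_2(\chi)=n$ has
conductor $n$ or $4n$, so there are at most $3n$ of them. Hence at most
$3n^2$ primitive characters have $f_2(\chi)\le n$. The $j$-th smallest of
the numbers $f_2(\chi)$, for $\chi$ a character of $\Gamma$, is therefore
at least $\sqrt{j/3}$. Thus
\[
\frac1{D^2}\le\sum_\sigma x_\sigma^2=\frac1k\sum_\chi|s_\chi|^2
\le\frac1k\sum_{j=1}^k\sqrt{\frac3j}\le2\sqrt{\frac3k}.
\]
This gives $k\le12D^4$, and $D\in F$ by Lemma~\ref{lem:field}.
\end{proof}

\section{Spherical categories of small dimension}\label{sec:spherical}

In this section we work in the spherical setting, so that $f_m=f$. Here
is the list of all nontrivial even primitive Dirichlet characters of
conductor less than $15$, with one entry in the second row for each
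character.
\[
\begin{array}{c|c|c|c|c|c|c|c}
\text{conductor}&5&7&8&9&11&12&13\\ \hline
\text{orders}&2&3,3&2&3,3&5,5,5,5&2&2,3,3,6,6
\end{array}
\]
We denote the character of conductor $5$ by $\chi_5$.

\begin{lem}\label{lem:cond}
If $k=4$, then $\sum_\chi f(\chi)^{-1/2}<2$ and
$\sum_{\chi\ne1}f(\chi)^{-1}\le\frac7{20}$. If $k\ge5$, then
$\sum_\chi f(\chi)^{-1/2}<k/\sqrt5$.
\end{lem}

\begin{proof}
Let $k=4$. If $\chi_5$ is not a character of $\Gamma$, the three
nontrivial conductors are at least $8,12,13$, in a suitable order. If
$\chi_5$ occurs and $\Gamma$ is cyclic, they are at least $5,15,15$. If
$\chi_5$ occurs and $\Gamma$ is not cyclic, the other two nontrivial
characters are $\psi$ and $\psi\chi_5$, with $\psi$ quadratic of
conductor prime to $5$. The conductors are then at least $5,8,40$. For
each of the three triples, the sum of the $f^{-1/2}$ is less than $0.97$
and the sum of the $f^{-1}$ is at most $7/20$.

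For $k=5$ the sum $\sum_\chi f(\chi)^{-1/2}$ is at most
$1+4/\sqrt{11}<2.21<\sqrt5$. For $k=7$ it is at most
$1+6/\sqrt{15}<7/\sqrt5$.

For $k=6$ the nontrivial characters have orders $2,3,3,6,6$. If the
quadratic one is $\chi_5$, their conductors are at least $5,7,7,35,35$,
because the conductor of a cubic character is prime to $5$. Otherwise
they are at least $8,7,7,13,13$. In both cases the sum is less than
$2.67<6/\sqrt5$.

For $k\ge8$, the eight smallest conductors are at least
$1,5,7,7,8,9,9,11$. They contribute less than $3.53<8/\sqrt5$, and each
further character contributes less than $1/\sqrt5$.
\end{proof}

\begin{thm}\label{thm:finite}
If $D$ is the dimension of a spherical fusion category and $D'$ is a
Galois conjugate of $D$, then
\begin{equation}\label{eq:diff}
\Bigl|\frac1D-\frac1{D'}\Bigr|\le\frac1{\sqrt5}.
\end{equation}
For $M<\sqrt5$, there are only finitely many spherical fusion categories
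of dimension at most $M$, up to tensor equivalence.
\end{thm}

\begin{proof}
For $k=1$ the inequality is trivial. For $k=2,3,4$, the right-hand side
of Eq.~\eqref{eq:l2} is at most $\frac15$, $\frac4{21}$ and $\frac7{40}$
respectively, by the table and Lemma~\ref{lem:cond}. For $k\ge5$, all the
numbers $x_\sigma$ lie strictly between $0$ and $1/\sqrt5$, by
Corollary~\ref{cor:bounds} and Lemma~\ref{lem:cond}. This proves
Eq.~\eqref{eq:diff}.

If $D\le M<\sqrt5$, then $k\le4$ by the last observation, and every
conjugate satisfies $1/D'\ge1/M-1/\sqrt5>0$. So $D$ is an algebraic
integer of bounded degree with bounded conjugates, which leaves finitely
many values. Each value is the dimension of only finitely many fusion
categories \cite[Theorem~1.1.1]{O19}.
\end{proof}

To list the dimensions below $2$, it remains to examine quadratic and
cubic fields.

\begin{prop}\label{prop:quad}
If $k=2$ and $1<D<2$, then $D=(5-\sqrt5)/2$ or $D=(15-5\sqrt5)/2$.
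\end{prop}

\begin{proof}
Let $f$ be the conductor of $F$, and let $D'$ be the conjugate of $D$.
Put $x=1/D$ and $x'=1/D'$. We have $x>\frac12$, while
Theorem~\ref{thm:ineq} gives $x+x'\le1$ and $x-x'\le f^{-1/2}$. By
Lemma~\ref{lem:field}, $\varepsilon=D'/D=x/x'$ is a totally positive
unit, and
\[
1<\varepsilon\le\frac{x}{x-f^{-1/2}}<\frac1{1-2f^{-1/2}}.
\]
If $f\ge8$, then $\varepsilon<3.5$, so the trace
$\varepsilon+\varepsilon^{-1}$ equals $3$. But then $F=\QQ(\sqrt5)$, a
contradiction. Hence $f=5$ and $\varepsilon<9.5$. With
$\varphi=(1+\sqrt5)/2$, this leaves $\varepsilon=\varphi^2$ and
$\varepsilon=\varphi^4$.

If $\varepsilon=\varphi^2$, conjugation changes the sign of the algebraic
integer $\varphi D$, so $\varphi D=r\sqrt5$ with $r\in\ZZ$. Thus
$D=r(5-\sqrt5)/2$, and $r=1$.

If $\varepsilon=\varphi^4$, conjugation fixes $\varphi^2D$, so
$D=r\varphi^{-2}$ with $r\in\ZZ$. Now $x-x'=\sqrt5/r\le1/\sqrt5$ gives
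$r\ge5$, and $D<2$ gives $r\le5$. Hence
$D=5\varphi^{-2}=(15-5\sqrt5)/2$.
\end{proof}

\begin{prop}\label{prop:cubic}
If $k=3$ and $1<D<2$, then $D$ is the smallest root $\kappa$ of
$t^3-14t^2+49t-49$.
\end{prop}

\begin{proof}
Let $f$ be the conductor of $F$. Let $x_1=1/D>\frac12$, and let $x_2,x_3$
be its conjugates. Eq.~\eqref{eq:l1} gives
$\frac12<\frac13(1+2f^{-1/2})$, so $f<16$, i.e.\ $f\in\{7,9,13\}$. For a
nontrivial character $\chi$, put
\[
Q=|s_\chi|^2=x_1^2+x_2^2+x_3^2-x_1x_2-x_1x_3-x_2x_3 .
\]
Since $D$ is irrational, the $x_i$ are distinct, and
Theorem~\ref{thm:ineq} gives
\begin{equation}\label{eq:Q}
0<Q\le\frac1f,\qquad x_1+x_2+x_3\le1 .
\end{equation}

We first bound the norm $n=(x_1x_2x_3)^{-1}$ of $D$. The inequality of
arithmetic and geometric means gives $n>27$. On the other hand,
\[
Q=\bigl(x_2+x_3-\tfrac12x_1\bigr)^2+\tfrac34x_1^2-3x_2x_3 ,
\]
so $x_2x_3>\frac1{16}-\frac1{3f}$. It follows that $n<96f/(3f-16)$, which
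is less than $135$, $79$ and $55$ for $f=7$, $9$ and $13$ respectively.

Exactly one prime $p$ ramifies in $F$, namely $7$, $3$ or $13$, and
$(p)=\mathfrak p^3$. By Lemma~\ref{lem:field} the ideal $(D)$ is Galois
invariant. Hence $(D)=r\mathfrak p^j$ with a positive integer $r$ and
$0\le j\le2$, so that $n=r^3p^j$. The bounds on $n$ leave only the
following cases:
\[
j=0,\ r\in\{4,5\};\qquad\text{or}\qquad
(f,r,j,n)=(7,1,2,49),\ (7,2,1,56),\ (9,2,2,72).
\]

If $j=0$, the numbers $\eta_i=rx_i$ are the conjugates of an algebraic
integer generating $F$. Hence $\prod_{i<i'}(\eta_i-\eta_{i'})^2$ is at
least the discriminant $f^2\ge49$ of $F$. But
$\sum_{i<i'}(\eta_i-\eta_{i'})^2=2r^2Q\le50/7$, so the product is at most
$(50/21)^3<14$, a contradiction.

In the other three cases, $r/D$ lies in $\mathfrak p^{-2}$, which is
contained in the inverse different. Therefore $r(x_1+x_2+x_3)$ is an
integer. As $r\le2$ and $\frac12<x_1+x_2+x_3\le1$, we get
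$x_1+x_2+x_3=1$. Then $Q=1-3\Tr(D)/n$, and Eq.~\eqref{eq:Q} yields
\[
\frac27\le\frac{\Tr(D)}n<\frac13 .
\]
Since $D/r\in\mathfrak p$, the trace $\Tr(D)$ is divisible by $rp$. So
$\Tr(D)/n$ is a multiple of $\frac17$, $\frac14$ or $\frac1{12}$, for
$n=49$, $56$ or $72$ respectively. This is only possible for $n=49$ and
$\Tr(D)=14$. The second elementary symmetric function of the conjugates
of $D$ is $n(x_1+x_2+x_3)=49$, so $D$ is a root of the stated polynomial.
It is the smallest root, because $x_1>\frac12>x_2,x_3$.
\end{proof}

\begin{thm}\label{thm:list}
The global dimensions of spherical fusion categories that do not exceed
$2$ are precisely
\[
1,\qquad\frac{5-\sqrt5}2\approx1.382,\qquad\kappa\approx1.841,\qquad
\frac{15-5\sqrt5}2\approx1.910,\qquad2 .
\]
\end{thm}

\begin{proof}
Suppose that $1<D<2$. Then $D$ is irrational, so $k\ge2$. For $k\ge4$,
Eq.~\eqref{eq:l1} and Lemma~\ref{lem:cond} would give $1/D<\frac12$.
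Hence Proposition~\ref{prop:quad} or Proposition~\ref{prop:cubic}
applies.

Conversely, the five values are realized by $\Ve$, the Yang--Lee
category, the category of Remark~\ref{rem:sharp} with $p=7$ and $j=3$,
the Deligne square of the Yang--Lee category, and the representation
category of $\ZZ/2\ZZ$.
\end{proof}

\section{Property T}\label{sec:T}

We now drop the assumption of sphericality and work in the general
setting. The conductor inequality is then weaker for characters of even
conductor, and on its own it would allow dimensions such as $4-2\sqrt2$
and $3-\sqrt3$. These are excluded by comparing $D$ with the
Frobenius--Perron dimension.

\begin{lem}\label{lem:sph}
If $k=2$ and $1<D<2$, then $\cC$ admits a spherical structure.
\end{lem}

\begin{proof}
Denote the nontrivial automorphism of $F$ by a prime, and extend it to an
automorphism $\sigma$ of $\CC$. By Lemma~\ref{lem:field}, both $D$ and
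$\Delta$ lie in $F$. By (A), applied to $\cC^\sigma$, the number
$\beta=D'/\Delta\in F$ is an algebraic integer with $0<\beta\le1$. Its
conjugate is $\beta'=D/\Delta'$, and $0<\beta'<2$ by (B).

The norm $\beta\beta'$ is thus a positive integer less than $2$, so it
equals $1$. The trace $\beta+\beta'$ is then an integer which is at least
$2$ and less than $3$. Hence $\beta=\beta'=1$. By (A), $\cC^\sigma$
admits a spherical structure, and therefore so does $\cC$.
\end{proof}

\begin{thm}[Categorical property T]\label{thm:T}
Every fusion category over $\CC$ that is not equivalent to $\Ve$ has
global dimension at least $(5-\sqrt5)/2$. If its dimension is at most
$10/7$, then it is equivalent to the Yang--Lee category.
\end{thm}

\begin{proof}
Suppose that $1<D\le10/7$. Then $D$ is irrational, so $k\ge2$.

According to the table in Section~\ref{sec:spherical}, the only
nontrivial even primitive characters with $f_2(\chi)<4$ are the quadratic
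characters of conductors $8$ and $12$. For these, $f_2(\chi)$ equals $2$
and $3$. If $k=3$, neither of them occurs, and Eq.~\eqref{eq:l1} gives
$1/D\le\frac23$. If $k\ge4$, it gives
\[
\frac1D\le\frac1k\Bigl(1+\frac1{\sqrt2}+\frac1{\sqrt3}+\frac{k-3}2\Bigr)
<\frac12+\frac{0.79}k<\frac7{10}.
\]
Both bounds contradict $D\le10/7$, so $k=2$.

By Lemma~\ref{lem:sph}, $\cC$ admits a spherical structure, and
Theorem~\ref{thm:list} shows that $D=(5-\sqrt5)/2$. The Yang--Lee
category is the only spherical fusion category of this dimension
\cite[Example~5.1.2(iv)]{O19}.
\end{proof}

\section{Summary and outlook}

The reciprocals of the conjugates of a global dimension are matrix
coefficients of a congruence representation of the modular group, taken
along an orthonormal Galois orbit. Their Fourier coefficients are
therefore bounded in terms of conductors. This forces a gap above $1$ for
all fusion categories, and it determines the spherical dimensions up to
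$2$. The mechanism resembles the spectral gap of the congruence quotients
of $\mathrm{SL}_2(\ZZ)$, so the analogy with Kazhdan's property suggested
in \cite{ENO} is reflected in the proof.

Two problems are left open. We do not know whether
Theorem~\ref{thm:list} holds without sphericality. Our arguments show
that a further value would require $k\ge4$ and a character of $\Gamma$ of
even conductor. Nor do we know whether $\cX$ is discrete. By
Corollary~\ref{cor:degree}, a bounded sequence of distinct global
dimensions has bounded degree, so some of their conjugates must tend to
infinity. The conductor inequality rules this out for spherical
categories below $\sqrt5$. At $\sqrt5$ it no longer does so, already for
the field $\QQ(\sqrt5)$, and a further idea is needed.

\begin{thebibliography}{99}

\bibitem{B03} P.~Bantay, \emph{The kernel of the modular representation
and the Galois action in RCFT}, Commun. Math. Phys. \textbf{233} (2003),
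423--438.

\bibitem{B19} P.~Bantay, \emph{FC sets and twisters: the basics of
orbifold deconstruction}, arXiv preprint, December 2019.

\bibitem{BG} J.~de Boer and J.~Goeree, \emph{Markov traces and II$_1$
factors in conformal field theory}, Commun. Math. Phys. \textbf{139}
(1991), 267--304.

\bibitem{CG} A.~Coste and T.~Gannon, \emph{Remarks on Galois symmetry in
rational conformal field theories}, Phys. Lett. B \textbf{323} (1994),
316--321.

\bibitem{DLN} C.~Dong, X.~Lin and S.-H.~Ng, \emph{Congruence property in
conformal field theory}, Algebra Number Theory \textbf{9} (2015),
2121--2166; arXiv:1201.6644.

\bibitem{ENO} P.~Etingof, D.~Nikshych and V.~Ostrik, \emph{On fusion
categories}, Ann. of Math. (2) \textbf{162} (2005), 581--642.

\bibitem{GS} T.~Gannon and A.~Schopieray, \emph{Algebraic number fields
generated by dimensions in fusion rings}, arXiv preprint, 2019.

\bibitem{L14} H.~K.~Larson, \emph{Pseudo-unitary non-self-dual fusion
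categories of rank 4}, J. Algebra \textbf{415} (2014), 184--213.

\bibitem{M03} M.~M\"uger, \emph{From subfactors to categories and
topology II. The quantum double of tensor categories and subfactors},
J. Pure Appl. Algebra \textbf{180} (2003), 159--219.

\bibitem{NS} S.-H.~Ng and P.~Schauenburg, \emph{Congruence subgroups and
generalized Frobenius--Schur indicators}, Commun. Math. Phys.
\textbf{300} (2010), 1--46; arXiv:0806.2493.

\bibitem{O09} V.~Ostrik, \emph{On formal codegrees of fusion categories},
Math. Res. Lett. \textbf{16} (2009), 895--901.

\bibitem{O15} V.~Ostrik, \emph{Pivotal fusion categories of rank 3},
Mosc. Math. J. \textbf{15} (2015), 373--396.

\bibitem{O19} V.~Ostrik, \emph{Remarks on global dimensions of fusion
categories}, with an appendix by P.~Etingof and V.~Ostrik,
arXiv:1804.08761.

\end{thebibliography}

\end{document}
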